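# Exceptional times for directed polymers at the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We let the environment of the directed polymer on $\mathbb Z^d$, $d\ge3$, evolve by resampling each weight at rate one. At the critical point $\beta_c$, weak disorder holds almost surely at every fixed time. We prove that there is nevertheless a dense, uncountable set of exceptional times at which the partition function is unbounded and the endpoint localizes along a subsequence. At these times the central limit theorem fails. We also prove that below $\beta_c$ weak disorder holds at all times simultaneously, and that above $\beta_c$ the partition function decays exponentially at all times. The proof balances two logarithms. Along a sequence of scales $n$, a polymer spread out at scale $n$ doubles its mass with probability at least $c/\log n$, and the dynamics forgets such a doubling in time $C/\log n$.

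## 1. Introduction

The directed polymer in a random environment is a simple random walk on $\mathbb Z^d$ reweighted by an i.i.d. space-time potential. For $d\ge3$ it has a phase transition at an inverse temperature $\beta_c$. In the weak disorder phase, the normalized partition function $W_n$ has a finite positive limit and the polymer is diffusive [CY]. In the strong disorder phase, $W_n$ tends to zero and the endpoint localizes [CH].

Junk and Lacoin showed that $\beta_c$ itself belongs to the weak disorder phase [JL1, JL2]. In [JL3] they proved that $W_\infty$ has a power tail throughout this phase, and they singled out two problems:

- **(A)** to describe the free energy near $\beta_c$;
- **(B)** to find what separates $\beta=\beta_c$ from $\beta<\beta_c$.

Their recent paper [JL4] gives stretched exponential bounds for (A). It also gives a quantitative answer to (B): the critical moment of $W_n$ grows like a power of $n$ below $\beta_c$, and more slowly than any power at $\beta_c$. Still, the basic almost sure properties are the same in both cases. The martingale converges to a positive limit and the endpoint delocalizes.

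We give an almost sure answer to (B). If the environment evolves in time, these properties hold at *all* times when $\beta<\beta_c$, and both fail at a dense set of times when $\beta=\beta_c$.

The setting is borrowed from dynamical percolation [HPS]. Exceptional times exist for critical planar percolation [SS, GPS] but not in high dimension [HPS]. They have also been studied for critical first-passage percolation [DHHL]. For the polymer they exist in every dimension $d\ge3$.

The result has two limitations. We do not determine the Hausdorff dimension of the exceptional set, and we prove nothing new about (A).

## 2. Model and results

### 2.1. Definition and previous results

Fix $d\ge3$. Let $X$ be the simple random walk on $\mathbb Z^d$, with law $P$ and transition operator $D$. Under $\mathbb P$, let $(\omega_{n,x})_{n\ge1,x\in\mathbb Z^d}$ be i.i.d. and non-constant, with
$$\lambda(\beta):=\log\mathbb E[e^{\beta\omega_{1,0}}]<\infty\qquad\text{for all }\beta\in\mathbb R .$$
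For $\beta>0$ set $\xi_{n,x}=e^{\beta\omega_{n,x}-\lambda(\beta)}$. Given a nonzero finitely supported measure $\nu$ on $\mathbb Z^d$, define
$$\widehat W^\nu_0=\nu,\qquad \widehat W^\nu_n(x)=\xi_{n,x}\,D\widehat W^\nu_{n-1}(x),\qquad W_n^\nu=\sum_x\widehat W^\nu_n(x),\qquad \mu^\nu_n=\frac{\widehat W^\nu_n}{W^\nu_n}.$$
Thus $W_n^\nu$ is the partition function, a martingale for $\mathcal F_n=\sigma(\omega_{j,x}:j\le n)$, and $\mu_n^\nu$ is the law of the endpoint. We set $W_\infty^\nu=\liminf_n W_n^\nu$, which is almost surely a limit, and
$$\tau_u^\nu=\inf\{n\ge0:W_n^\nu\ge u\}.$$
The superscript is omitted when $\nu=\delta_0$. We write $\mathcal P$ for the set of finitely supported probability measures and $|\cdot|_q$ for the norm of $\ell^q(\mathbb Z^d)$. Finally, let
$$\mathfrak f(\beta)=\lim_n\tfrac1n\mathbb E\log W_n,\qquad \beta_c=\sup\{\beta:\mathfrak f(\beta)=0\},\qquad p^*(\beta)=\sup\{q:\sup_n\mathbb E[W_n^q]<\infty\}.$$
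We assume $\beta_c<\infty$, which holds for instance if $\omega_{1,0}$ is unbounded above. Throughout,
$$p:=1+\tfrac2d<2 .$$

We use the following results of Junk and Lacoin.

**Theorem A** ([JL1, JL2], [JL3, Corollaries 2.8 and 2.11], [JL4, Proposition 1.1]).

1. If $\beta\le\beta_c$ then $W_\infty>0$ almost surely. If $\beta>\beta_c$ then $\mathfrak f(\beta)<0$.
2. One has $p^*(\beta_c)=p$, and $p^*(\beta)>p$ for $\beta<\beta_c$.
3. If $\beta\le\beta_c$ and $q>p^*(\beta)$, then $\mathbb E[W_n^q]$ grows exponentially in $n$.

The next statement collects the tail and overshoot estimates of [JL3], in the form uniform in $\nu$ given in [JL4].

**Theorem B** ([JL3, Theorem 2.1 and Proposition 2.3], [JL4, Proposition 3.5 and Theorem 3.6]). *Let $\beta=\beta_c$. There are constants such that for all $u\ge1$, $\nu\in\mathcal P$ and $q>1$,*
$$\mathbb P(W_\infty\ge u)\ge cu^{-p},\qquad \mathbb P(\tau^\nu_u<\infty)\le Cu^{-p},\tag{2.1}$$
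$$\mathbb E\big[(W^\nu_{\tau^\nu_u})^q;\ \tau_u^\nu<\infty\big]\le C_q\,u^q\,\mathbb P(\tau^\nu_u<\infty).\tag{2.2}$$

**Theorem C** ([JL4, Theorem 2.3]). *Let $\beta=\beta_c$. There is $C$ such that $\mathbb E[W_N^p]\le C\log N$ for infinitely many $N$.*

### 2.2. Exceptional times

Attach an independent rate one Poisson clock to each site $(n,x)$. When it rings, replace $\omega_{n,x}$ by an independent copy. Started from $\mathbb P$, this defines a stationary, reversible, right-continuous process $(\omega(t))_{t\ge0}$.

We write $W_n(t)$ and $\mu_n(t)$ for the quantities computed in $\omega(t)$. For fixed $n$ they depend on finitely many sites, so they are piecewise constant in $t$. We call $t$ the *time* and $n$ the *length*.

For $\delta\in(0,1)$ define
$$\mathcal E_\delta=\Big\{t\ge0:\ \sup\{W_n(t):\ n\ge0,\ |\mu_n(t)|_\infty\ge\delta\}=\infty\Big\}.$$
If $t\in\mathcal E_\delta$, then along a sequence of lengths the partition function tends to infinity while a single site carries a fraction $\delta$ of it. By Fubini's theorem, $\mathcal E_\delta$ almost surely has zero Lebesgue measure.

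**Theorem 2.1.** *Let $\beta=\beta_c$. There is $\delta>0$ such that, almost surely, $\mathcal E_\delta$ contains a dense $G_\delta$ subset of $[0,\infty)$. In particular, it meets every open interval in an uncountable set. If $\omega_{1,0}$ is unbounded above, this holds for every $\delta<1$.*

Nothing of this kind happens at any other temperature.

**Theorem 2.2.** *Fix $\beta\neq\beta_c$. Almost surely, the following holds for every compact interval $I\subset[0,\infty)$.*

1. *If $\beta<\beta_c$, then $W_n(t)\to W_\infty(t)$ and $|\mu_n(t)|_\infty\to0$ uniformly in $t\in I$, and*
$$0<\inf_{t\in I}W_\infty(t)\le\sup_{t\in I}W_\infty(t)<\infty .$$
2. *If $\beta>\beta_c$, then $\frac1n\log W_n(t)\to\mathfrak f(\beta)<0$ uniformly in $t\in I$.*

**Corollary 2.3.** *The variable $\sup_{t\le1}\sup_nW_n(t)$ is almost surely infinite if $\beta=\beta_c$, and almost surely finite otherwise. At $\beta_c$ there is almost surely a dense set of times at which $\sum_n|\mu_n(t)|_2^2=\infty$ and the endpoint does not satisfy the central limit theorem.*

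The corollary is immediate from the two theorems. For its last claim, note that if probability measures converge weakly to a non-degenerate Gaussian, then their largest atoms tend to zero.

### 2.3. Doubling considerations

In this subsection $\beta=\beta_c$. The proof of Theorem 2.1 rests on three estimates involving the doubling probability
$$a(\nu):=\mathbb P(\tau_2^\nu<\infty),\qquad\nu\in\mathcal P .$$

The first says that, however spread out $\nu$ is, a large partition function comes with a localized endpoint.

**Proposition 2.4.** *There is $\delta_*\in(0,1)$ such that for all $\nu\in\mathcal P$ and $u\ge2$,*
$$\mathbb P\big(\tau_u^\nu<\infty,\ |\mu^\nu_{\tau^\nu_u}|_\infty\ge\delta_*\big)\ge\delta_*\,\mathbb P(\tau^\nu_u<\infty).$$

For $\nu=\delta_0$ this is proved in [JL3, Section 4]. We need uniformity in $\nu$. We obtain it from a quadratic Lyapunov function, an idea which goes back to Carmona and Hu [CH] and is also used in [JL1].

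The second estimate bounds $a$ from below for every measure of a given diameter. Let $\mathcal P_m$ be the set of $\nu\in\mathcal P$ supported on sites of a single parity in $\{|x|_1\le m\}$. Note that $\mu_n\in\mathcal P_m$ whenever $n\le m$.

**Proposition 2.5.** *There are $c_0>0$ and an infinite set $\mathcal M\subset\mathbb N$ such that*
$$a(\rho)\ge\frac{c_0}{\log m}\qquad\text{for all }m\in\mathcal M\text{ and }\rho\in\mathcal P_m .$$

The third estimate is dynamical. Let $\varphi(w)=\min\{(w-2)_+,1\}$ and
$$F^\nu=\varphi(W^\nu_\infty),\qquad \Gamma_\nu(t)=\operatorname{Cov}\big(F^\nu(\omega(0)),F^\nu(\omega(t))\big).$$

**Proposition 2.6.** *There are $T\ge1$ and $C$ such that for all $\nu\in\mathcal P$ and $t\in[0,T]$,*
$$0\le\Gamma_\nu(t)\le a(\nu)^{1-t/T}\big(C|\nu|_\infty^{1/3}\big)^{t/T}.$$

Suppose that $m\in\mathcal M$ and that $\rho\in\mathcal P_m$ has atoms smaller than a negative power of $m$. Then a doubling has probability at least of order $1/\log m$, while a unit time interval offers at least of order $\log m$ nearly independent attempts. The two logarithms cancel, so we must avoid losing even a factor $\log\log m$.

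### 2.4. Conjectured size of the exceptional set

The following discussion is heuristic and is not used in the proofs. In the critical Derrida–Retaux model [DR], a positive value at generation $k$ is expected to have probability of order $k^{-2}$ and to rely on about $k^2$ leaves. Suppose the same is true of a doubling of $W_n$ between lengths $e^k$ and $e^{k+1}$. Each $k$ would then contribute a bounded number of time intervals of length $k^{-2}$ in $[0,1]$. This suggests the following.

**Conjecture 2.7.** *At $\beta_c$, for small $\delta$, the set $\mathcal E_\delta$ has Hausdorff dimension $1/2$ for every $d\ge3$.*

### 2.5. Organization of the paper

The three propositions are proved in Section 3, Theorem 2.1 in Section 4, and Theorem 2.2 in Section 5.

### 2.6. Notation

We write $\|\cdot\|_q$ for the norm of $L^q(\mathbb P)$, and $\chi=\mathbb E[\xi_{1,0}^2]$. The shift $(\theta_{n,x}\omega)_{j,y}=\omega_{n+j,x+y}$ also acts on functions of $\omega$. The constants $c,C$ may depend on $d$, $\beta$, the law of $\omega$ and fixed exponents. They never depend on an initial measure.

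We use the von Bahr–Esseen inequality [vBE]: for martingale differences $(\Delta_i)$ and $q\in[1,2]$,
$$\mathbb E\Big|\sum_i\Delta_i\Big|^q\le2\sum_i\mathbb E|\Delta_i|^q.\tag{2.3}$$

## 3. Proof of the results of Section 2.3

Throughout this section $\beta=\beta_c$.

### 3.1. Proof of Proposition 2.4

Since $2>p$, Theorem A shows that $\mathbb E[W_r^2]$ grows exponentially. As $W_r^2\le(2r+1)^d|\widehat W_r|_2^2$, we can fix $r$ with $\mathbb E|\widehat W_r|_2^2\ge2$.

Let $\rho$ be any finitely supported measure. Expanding the square and dropping the nonnegative cross terms between different starting points gives
$$\mathbb E|\widehat W_r^\rho|_2^2\ge|\rho|_2^2\;\mathbb E|\widehat W_r|_2^2\ge2|\rho|_2^2 .$$
Since $D$ contracts $\ell^2$, we also have $\mathbb E|\widehat W^\rho_j|_2^2\le\chi^j|\rho|_2^2$. Hence the function $Y(\rho)=\sum_{j=0}^{r-1}\mathbb E|\widehat W_j^\rho|_2^2$ satisfies, with $K=r\chi^r$,
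$$Y(\rho)\le K|\rho|_2^2,\qquad \mathbb E\,Y(\widehat W_1^\rho)-Y(\rho)=\mathbb E|\widehat W_r^\rho|_2^2-|\rho|_2^2\ge|\rho|_2^2.\tag{3.1}$$

Fix $\nu\in\mathcal P$ and $u\ge2$. We drop the superscript $\nu$ in the rest of this proof and write $\tau=\tau_u^\nu$. By (3.1) and the Markov property,
$$S_n:=\sum_{j<n}\mathbb E\big[|\widehat W_j|_2^2;\ \tau>j\big]\le K\,\mathbb E|\widehat W_{\tau\wedge n}|_2^2 .\tag{3.2}$$
The right-hand side is at most $K\,\mathbb E[W_{\tau\wedge n}^2]$, which is bounded in $n$ by (2.2). So the series converges, and its general term $\mathbb E[|\widehat W_n|_2^2;\tau>n]$ tends to zero. Letting $n\to\infty$ in (3.2) yields
$$S_\infty\le K\,\mathbb E\big[|\widehat W_\tau|_2^2;\ \tau<\infty\big]\le K\,\mathbb E\big[W_\tau^2|\mu_\tau|_\infty;\ \tau<\infty\big].$$

On the other hand,
$$\mathbb E[(W_{j+1}-W_j)^2\mid\mathcal F_j]=(\chi-1)|D\widehat W_j|_2^2\le\chi|\widehat W_j|_2^2,$$
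so that $\mathbb E[(W_{\tau\wedge n}-1)^2]\le\chi S_\infty$. On $\{\tau<\infty\}$ we have $W_\tau-1\ge W_\tau/2$. Setting $\eta=1/(8\chi K)$, we obtain
$$\mathbb E\big[W_\tau^2|\mu_\tau|_\infty;\ \tau<\infty\big]\ge2\eta\,\mathbb E\big[W_\tau^2;\ \tau<\infty\big].$$

Let $L=\{\tau<\infty,\ |\mu_\tau|_\infty\ge\eta\}$. The last display implies $\mathbb E[W_\tau^2;L]\ge\eta\,\mathbb E[W_\tau^2;\tau<\infty]$. By Cauchy–Schwarz and (2.2),
$$\eta u^2\,\mathbb P(\tau<\infty)\le\mathbb E[W_\tau^2;L]\le\big(C_4u^4\,\mathbb P(\tau<\infty)\,\mathbb P(L)\big)^{1/2}.$$
The claim follows with $\delta_*=\min(\eta,\eta^2/C_4)$. ∎

### 3.2. Two auxiliary estimates

Call $\delta\in(0,1)$ *admissible* if $\delta\le\delta_*$, or if $\omega_{1,0}$ is unbounded above. Define
$$E^\nu_{A,\delta}=\{W_\infty^\nu\ge A\}\cap\{\exists n:\ W^\nu_n\ge A,\ |\mu_n^\nu|_\infty\ge\delta\}.$$

**Lemma 3.1.** *For all $\nu\in\mathcal P$ and $u\ge2$,*
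$$\mathbb P(\tau_u^\nu<\infty)\le Cu^{-p}a(\nu).\tag{3.3}$$
*For $A\ge3$ and $\delta$ admissible, there is $c_{A,\delta}>0$ such that for all $\nu\in\mathcal P$,*
$$\mathbb P(E^\nu_{A,\delta})\ge c_{A,\delta}\,a(\nu).\tag{3.4}$$

*Proof.* On $\{\tau_2^\nu<\infty\}$, the strong Markov property and (2.1) bound the conditional probability of $\{\tau_u^\nu<\infty\}$ by $C(W^\nu_{\tau_2^\nu}/u)^p$. Taking $C\ge1$, this also holds when $W^\nu_{\tau_2^\nu}\ge u$. Now (2.2) gives (3.3).

For (3.4) we use the inequality
$$W_\infty^\nu\ge\widehat W^\nu_n(x)\,\theta_{n,x}W_\infty,\tag{3.5}$$
with $n$ a stopping time and $x$ a maximizer of $\mu_n^\nu$. The last factor is then independent of the past, and its tail is bounded below by (2.1).

By Proposition 2.4, with probability at least $\delta_*a(\nu)$ the length $\tau_2^\nu$ is finite and $\widehat W^\nu$ has an atom of size $2\delta_*$ at that length. If the last factor in (3.5) is at least $A/\delta_*$, then $W_\infty^\nu\ge2A$. Hence $\mathbb P(\tau_A^\nu<\infty)\ge c_Aa(\nu)$.

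Let $\sigma=\inf\{n:W_n^\nu\ge A,\ |\mu_n^\nu|_\infty\ge\delta\}$. We claim that $\mathbb P(\sigma<\infty)\ge c_\delta\,\mathbb P(\tau_A^\nu<\infty)$. For $\delta\le\delta_*$ this is Proposition 2.4.

Otherwise $\omega_{1,0}$ is unbounded above. Work on the event that $n=\tau_A^\nu$ is finite and $|\mu^\nu_n|_\infty\ge\delta_*$, and choose $y$ with $z:=D\mu_n^\nu(y)\ge\delta_*/(2d)$. Then
$$W^\nu_{n+1}/W^\nu_n=z\xi_{n+1,y}+R,$$
where, given the past, $R\ge0$ is independent of $\xi_{n+1,y}$ and has mean at most one. With conditional probability at least some $c_\delta>0$, we have $R\le2$ and $z\xi_{n+1,y}\ge2/(1-\delta)$. In that case $\sigma\le n+1$, which proves the claim.

Finally apply (3.5) at $\sigma$, requiring the last factor to be at least $1/\delta$. ∎

**Lemma 3.2.** *For $q\in(1,2]$ there is $c>0$ such that for all $n$,*
$$\mathbb E[W_{n+1}^q]-\mathbb E[W_n^q]\ge c\,\mathbb E\big[W_n^q|\mu_n|_\infty^2\big].$$

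*Proof.* We have $W_{n+1}/W_n=\sum_xD\mu_n(x)\xi_{n+1,x}$. The largest coefficient $z$ lies in $[|\mu_n|_\infty/(2d),\,1/(2d)]$. Averaging out all the other weights, Jensen's inequality gives
$$\mathbb E[(W_{n+1}/W_n)^q\mid\mathcal F_n]\ge g(z),\qquad g(z):=\mathbb E[(1+z(\xi_{1,0}-1))^q].$$
Here $g(0)=1$ and $g'(0)=0$. On $[0,1/(2d)]$,
$$g''\ge q(q-1)\,\mathbb E\big[(\xi_{1,0}-1)^2\max(1,\xi_{1,0})^{q-2}\big]>0 .$$
Thus $g(z)\ge1+cz^2$. ∎

### 3.3. Proof of Proposition 2.5

We first find one spread-out measure with a large doubling probability. We then transfer the bound by convexity.

*Step 1: for every $n$,*
$$\mathbb E[W_n^p\,a(\mu_n)]\ge c_1,\tag{3.6}$$
*with $c_1>0$ independent of $n$.*

By (2.1), the Markov property at $n$, and (3.3),
$$c(2u)^{-p}\le\mathbb P(\tau_u<\infty)\le\mathbb P\Big(\max_{j\le n}W_j\ge u/2\Big)+Cu^{-p}\,\mathbb E[W_n^p\,a(\mu_n)].$$
For fixed $n$, the first term on the right is $O(u^{-2})=o(u^{-p})$. Multiply by $u^p$ and let $u\to\infty$.

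*Step 2: for every large $N$ as in Theorem C, there is $\nu\in\mathcal P$ with*
$$|\nu|_\infty\le N^{-1/4}\quad\text{and}\quad a(\nu)\ge c/\log N.\tag{3.7}$$

Summing Lemma 3.2 with $q=p$, we find $n<N$ such that $\mathbb E[W_n^p|\mu_n|_\infty^2]\le CN^{-1}\log N$. Therefore
$$\mathbb E\big[W_n^p;\ |\mu_n|_\infty>N^{-1/4}\big]\le CN^{-1/2}\log N\le c_1/2 .$$
Since $a\le1$, (3.6) gives
$$\mathbb E\big[W_n^p\,a(\mu_n);\ |\mu_n|_\infty\le N^{-1/4}\big]\ge c_1/2 .$$
As $\mathbb E[W_n^p]\le\mathbb E[W_N^p]\le C\log N$, some realization of $\mu_n$ satisfies (3.7).

*Step 3: a convex substitute for $a$.* For $\rho\in\mathcal P$ let $\Phi(\rho)=\mathbb E[(W_\infty^\rho-2)_+]$. Using (3.4) with $A=3$, and integrating (3.3) over $u\geq 2$, we get
$$c\,a(\rho)\le\Phi(\rho)\le C\,a(\rho).\tag{3.8}$$
Since $W_\infty^\rho=\sum_y\rho(y)\theta_{0,y}W_\infty$, the function $\Phi$ is convex, invariant under translations, and $1$-Lipschitz for $|\cdot|_1$.

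*Step 4: smoothing $\nu$.* Fix $q\in(1,p)$ and let $r=\lfloor N^{1/(8d)}\rfloor$. Let $\mathcal H=\sigma(\omega_{j,x}:j>r)$ and
$$\zeta_y=\theta_{0,y}W_\infty-\mathbb E[\theta_{0,y}W_\infty\mid\mathcal H].$$
The variable $\mathbb E[W_\infty^\nu\mid\mathcal H]$ has the law of $W_\infty^{D^r\nu}$. Hence
$$|\Phi(\nu)-\Phi(D^r\nu)|\le\Big\|\sum_y\nu(y)\zeta_y\Big\|_q .$$

Split $\mathbb Z^d$ into its $(2r+1)^d$ classes modulo $2r+1$. Given $\mathcal H$, the $\zeta_y$ in one class are centered and independent, because they depend on disjoint sets of the remaining weights. Moreover $\|\zeta_y\|_q\le2\|W_\infty\|_q<\infty$. Applying (2.3) in each class and Hölder's inequality over the classes,
$$\mathbb E\Big|\sum_y\nu(y)\zeta_y\Big|^q\le C(2r+1)^{d(q-1)}\sum_y\nu(y)^q\le C\big((2r+1)^d|\nu|_\infty\big)^{q-1}\le CN^{-(q-1)/8}.$$
Thus $\Phi(D^r\nu)\ge\Phi(\nu)-CN^{-c}$.

*Step 5: transfer.* Let $m=\lfloor r^{1/4}\rfloor$ and $\rho\in\mathcal P_m$. After a translation, $\rho$ is supported on even sites $z$ with $|z|_1\le2m$. For even $z$, the simple random walk satisfies the standard estimate
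$$|D^r\delta_z-D^r\delta_0|_1\le C|z|_1r^{-1/2}.$$
It follows that $|\rho*D^r\nu-D^r\nu|_1\le Cmr^{-1/2}\le CN^{-c}$.

The measure $\rho*D^r\nu$ is a convex combination of translates of $\rho$. By Steps 3 and 4,
$$\Phi(\rho)\ge\Phi(\rho*D^r\nu)\ge\Phi(\nu)-CN^{-c}.$$
With (3.7) and (3.8), this gives $a(\rho)\ge c/\log N$ for large $N$. Since $\log N\le C\log m$ and there are infinitely many such $N$, the proposition follows. ∎

### 3.4. Proof of Proposition 2.6

Let $F=\sum_{k\ge0}F_k$ be the Efron–Stein decomposition of $F\in L^2(\mathbb P)$ according to degree. The resampling semigroup multiplies $F_k$ by $e^{-kt}$. Hence, for $F,G\in L^2(\mathbb P)$,
$$\operatorname{Cov}\big(F(\omega(s)),G(\omega(t))\big)=\sum_{k\ge1}e^{-k|t-s|}\,\mathbb E[F_kG_k].\tag{3.9}$$
In particular $\Gamma_\nu\ge0$, and by Hölder's inequality
$$\Gamma_\nu(t)\le\Gamma_\nu(0)^{1-t/T}\,\Gamma_\nu(T)^{t/T}\qquad(0\le t\le T).$$
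This interpolation is a familiar tool in the study of chaos [Cha]. We have $\Gamma_\nu(0)\le\mathbb P(W_\infty^\nu>2)\le a(\nu)$. So it suffices to find $T\ge1$ with
$$\Gamma_\nu(T)\le C|\nu|_\infty^{1/3}.\tag{3.10}$$

We remove the nonlinearity $\varphi$ by an argument of Newman [N]. The functions $G_\pm=W_n^\nu\pm\varphi(W_n^\nu)$ are both nondecreasing in $\omega$. Condition on the set of sites resampled before time $T$. Then $G_+(\omega(0))$ and $G_-(\omega(T))$ are nondecreasing functions of independent variables, and their means do not depend on that set. By Harris' inequality, their covariance is nonnegative.

The pair $(\omega(0),\omega(T))$ is exchangeable, so the cross terms in this covariance cancel. We are left with
$$\operatorname{Cov}\big(\varphi(W_n^\nu(0)),\varphi(W_n^\nu(T))\big)\le\operatorname{Cov}\big(W_n^\nu(0),W_n^\nu(T)\big)\le E_\nu^{\otimes2}[\chi_T^{\,L}]-1 .\tag{3.11}$$
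Here $\chi_T=1+e^{-T}(\chi-1)$, and $L$ counts the $j\ge1$ at which two independent walks started from $\nu$ meet.

Let $\pi<1$ be the probability that two walks started from the same site meet again. Fix $T\ge1$ with $\pi\chi_T<1$. Since $P_\nu^{\otimes2}(L\ge k)=\pi^{k-1}P_\nu^{\otimes2}(L\ge1)$, the right-hand side of (3.11) is at most
$$C\,P_\nu^{\otimes2}(L\ge1)\le C\sum_{j\ge1}|D^j\nu|_\infty\le C\sum_{j\ge1}\min\big(|\nu|_\infty,\,j^{-3/2}\big)\le C|\nu|_\infty^{1/3}.$$
Letting $n\to\infty$ in (3.11) gives (3.10) by bounded convergence. ∎

## 4. Proving Theorem 2.1

### 4.1. Reduction to a single interval

Let $\beta=\beta_c$ and fix an admissible $\delta$. For an open interval $I\subset(0,\infty)$ and $M>0$, set
$$H(I,M)=\{\exists t\in I,\ \exists n:\ W_n(t)\ge M,\ |\mu_n(t)|_\infty\ge\delta\}.$$

**Proposition 4.1.** *If $0<|I|\le1$ and $M>0$, then $\mathbb P(H(I,M))=1$.*

*Proof of Theorem 2.1.* Let $U_M$ be the interior of the set of $t$ for which some $n$ satisfies $W_n(t)\ge M$ and $|\mu_n(t)|_\infty\ge\delta$. If this condition holds at $t$, then it holds on an interval $[t,t+\varepsilon)$, because only finitely many sites are involved.

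Apply Proposition 4.1 to all rational intervals and all integers $M$. Almost surely, every $U_M$ is open and dense. By Baire's theorem, $\bigcap_MU_M$ is a dense $G_\delta$ set, and it is contained in $\mathcal E_\delta$. ∎

### 4.2. Proof of Proposition 4.1

Let $\mathcal G_n$ be generated by the trajectories $(\omega_{j,x}(t))_{t\ge0}$ with $j\le n$. We bound $\mathbb P(H(I,M)\mid\mathcal G_n)$ from below by a second moment argument, and then let $n\to\infty$.

Fix $\eta>0$. By Theorem A, there is $w>0$ with $\mathbb P(\inf_nW_n<w)\le\eta$. Set $A=\max(3,M/w)$.

*Choice of the length.* Fix $q\in(1,p)$ and take a large $m\in\mathcal M$. Since $\sup_n\mathbb E[W_n^q]<\infty$, Lemma 3.2 provides $n=n(m)\in[m/2,m]$ such that
$$\mathbb E\big[W_n^q|\mu_n|_\infty^2\big]\le C/m .$$
Consider the $\mathcal G_n$-measurable set of times
$$J=\{t\in I:\ W_n(t)\ge w,\ |\mu_n(t)|_\infty\le m^{-1/4}\}.$$
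For each $t\in I$, and for $m$ large,
$$\mathbb P(t\notin J)\le\eta+Cw^{-q}m^{-1/2}\le2\eta .$$
By Markov's inequality,
$$\mathbb P(|J|\ge|I|/2)\ge1-4\eta.\tag{4.1}$$

*The conditional setting.* Write $\mathbb P'$, $\mathbb E'$ and $\operatorname{Cov}'$ for quantities conditioned on $\mathcal G_n$. Under $\mathbb P'$, the process $\omega'(t)=\theta_{n,0}\,\omega(t)$ is a fresh copy of the dynamics. The measures $\rho_t:=\mu_n(t)\in\mathcal P_m$ are deterministic and piecewise constant in $t$. Put
$$a_t=a(\rho_t),\qquad F_t=F^{\rho_t}(\omega'(t)),\qquad E_t=\{\omega'(t)\in E^{\rho_t}_{A,\delta}\}.$$
Since $A\ge3$, we have $\mathbf 1_{E_t}\le F_t$. By (3.4) and the definition of $F^\nu$,
$$c_{A,\delta}\,a_t\le\mathbb P'(E_t)\le\mathbb E'[F_t]\le a_t.\tag{4.2}$$

Proposition 2.5 gives $a_t\ge c_0/\log m$. So for $t\in J$ and $m$ large, $C|\rho_t|_\infty^{1/3}/a_t\le m^{-1/13}$. With $\gamma=1/(13T)$, Proposition 2.6 then yields
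$$\Gamma_{\rho_t}(v)\le a_t\,m^{-\gamma v}\qquad(0\le v\le1).$$
Applying Cauchy–Schwarz in (3.9), we obtain for $s,t\in J$
$$\operatorname{Cov}'(F_s,F_t)\le\big(\Gamma_{\rho_s}(|t-s|)\,\Gamma_{\rho_t}(|t-s|)\big)^{1/2}\le\sqrt{a_sa_t}\;m^{-\gamma|t-s|}.\tag{4.3}$$

*The second moment.* Let
$$Z=\int_J\frac{\mathbf 1_{E_t}}{a_t}\,dt .$$
By (4.2), $\mathbb E'[Z]\ge c_{A,\delta}|J|$. By (4.2) and (4.3),
$$\mathbb E'[Z^2]\le\iint_{J^2}\frac{\mathbb E'[F_sF_t]}{a_sa_t}\,ds\,dt\le1+\frac{\log m}{c_0}\iint_{I^2}m^{-\gamma|t-s|}\,ds\,dt\le1+\frac{2}{c_0\gamma}.$$
This bound does not depend on $m$. On the event $\{|J|\ge|I|/2\}$, Cauchy–Schwarz therefore gives
$$\mathbb P'(Z>0)\ge\kappa:=\frac{c_{A,\delta}^2|I|^2}{4\,(1+2/(c_0\gamma))}>0 .$$

*Conclusion.* We have
$$W_{n+j}(t)=W_n(t)\,W_j^{\rho_t}(\omega'(t)),\qquad \mu_{n+j}(t)=\mu_j^{\rho_t}(\omega'(t)).$$
Since $wA\ge M$, the event $\{Z>0\}$ implies $H(I,M)$. By (4.1), for all large $m\in\mathcal M$,
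$$\mathbb P\Big(\mathbb P\big(H(I,M)\mid\mathcal G_{n(m)}\big)\ge\kappa\Big)\ge1-4\eta .$$
As $m\to\infty$, the conditional probability converges almost surely to $\mathbf 1_{H(I,M)}$ by Lévy's zero–one law. Hence $\mathbb P(H(I,M))\ge1-4\eta$, and $\eta$ was arbitrary. ∎

## 5. Proof of Theorem 2.2

### 5.1. Preparation for the subcritical case

Assume $\beta<\beta_c$. By Theorem A, we can fix $q$ and $q'$ with
$$p<q<q'<\min(p^*(\beta),2).$$

We reveal the weights one site at a time, in order of increasing length. In this filtration, the increment of the partition function at the site $(j,x)$ is
$$(\xi_{j,x}-1)\,D\widehat W_{j-1}(x).\tag{5.1}$$

Sharper versions of the next lemma follow from Junk's local limit theorem [J]. We include a short proof of what we need.

**Lemma 5.1.** *There is $\alpha>0$ such that $\sum_x\mathbb E[\widehat W_n(x)^q]\le Cn^{-1-\alpha}$ for all $n\ge1$.*

*Proof.* Write $\widehat W_s(B)=\sum_{x\in B}\widehat W_s(x)$. We start with two bounds on this quantity.

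Interpolating between $L^1$ and $L^{q'}$ gives, for some $\vartheta>0$,
$$\|\widehat W_s(B)\|_q\le CP(X_s\in B)^\vartheta\le Ce^{-c\,\mathrm{dist}(0,B)^2/s}.\tag{5.2}$$

Next, the increments of the Doob martingale of $\widehat W_s(B)$ are those in (5.1), multiplied by $P(x+X_{s-j}\in B)\in[0,1]$. Let $\ell=\lfloor s/2\rfloor$. We have $\mathbb E[\widehat W_s(B)\mid\mathcal F_\ell]\le C|B|s^{-d/2}W_\ell$. Burkholder's inequality for martingale transforms [B] therefore gives
$$\|\widehat W_s(B)\|_q\le C|B|s^{-d/2}+C\|W_s-W_\ell\|_q .\tag{5.3}$$
The last term tends to zero as $s\to\infty$.

Fix $\varepsilon\in(0,1)$ and $n$. For $1\le r\le n$, let $b(r)$ be the supremum of $\|\widehat W_{n-r}(B)\|_q$ over cubes $B$ of side $\lceil\sqrt r\,\rceil$. Note that $b(r)\le\sup_j\|W_j\|_q<\infty$.

Let $K\ge4$ be an integer with $Kr\le n$, and tile $\mathbb Z^d$ by cubes $B'$ of side $\lceil\sqrt{Kr}\,\rceil$. Decompose according to the position at length $n-Kr$. Minkowski's inequality, applied first conditionally on $\mathcal F_{n-Kr}$, gives
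$$\|\widehat W_{n-r}(B)\|_q\le b(Kr)\sum_{B'}\max_{y\in B'}\|\widehat W_{(K-1)r}(B-y)\|_q .$$
At most $C(\log K)^d$ cubes $B'$ lie within distance $\sqrt{Kr}\log K$ of $B$. By (5.3), each contributes at most $CK^{-d/2}$ once $r\ge r_0(K)$. By (5.2), the other cubes contribute at most $Ce^{-c(\log K)^2}$ in total. The constants do not depend on $K$. Thus, for $K$ large,
$$b(r)\le K^{-d/2+\varepsilon}\,b(Kr)\qquad(r_0\le r\le n/K).$$

Iterating gives $b(r_0)\le C_\varepsilon n^{-d/2+\varepsilon}$. The last $r_0$ steps cost only a constant factor, so
$$\max_x\|\widehat W_n(x)\|_q\le C_\varepsilon n^{-d/2+\varepsilon}.$$
Use this for $|x|_1\le n^{1/2+\varepsilon}$, and (5.2) for the other sites. We get
$$\sum_x\mathbb E[\widehat W_n(x)^q]\le C_\varepsilon\, n^{-\frac d2(q-1)+(d+2)\varepsilon}.$$
Since $\frac d2(q-1)>1$, it remains to take $\varepsilon$ small. ∎

For a bounded function $G$ of finitely many weights, let $G^{(i)}$ be its value after resampling the site $i$, and set
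$$\mathcal D(G)=\tfrac12\sum_i\mathbb E\big[(G-G^{(i)})^2\big].$$

**Lemma 5.2.** *There is a universal constant $C$ such that*
$$\mathbb E\Big[\sup_{t\le1}G(\omega(t))^2\Big]\le C\big(\mathbb E[G^2]+\mathcal D(G)\big).$$

*Proof.* We use the forward–backward martingale decomposition of [LZ]. Let $\mathcal L$ be the generator of the dynamics. The martingale
$$M_t=G(\omega(t))-G(\omega(0))-\int_0^t\mathcal LG(\omega(s))\,ds$$
satisfies $\mathbb E[M_1^2]=2\mathcal D(G)$. By reversibility, the same holds for the martingale $\widetilde M$ built from the process run backwards from time $1$. Outside the finitely many jump times,
$$2\big(G(\omega(t))-G(\omega(0))\big)=M_t+\widetilde M_{1-t}-\widetilde M_1 .$$
Conclude with Doob's inequality and right-continuity. ∎

### 5.2. Proof of Theorem 2.2(1)

By stationarity, it suffices to treat $I=[0,1]$. Define
$$V_\ell=\sup_{n\ge\ell}\big(|W_n-W_\ell|+|\widehat W_n|_\infty\big)\quad(\ell\ge0),\qquad V_\ell=2\sup_nW_n\quad(\ell<0).$$
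Apply (2.3) to the increments (5.1), and use Doob's inequality and Lemma 5.1. This gives
$$\mathbb E[V_\ell^q]\le C(1+\ell_+)^{-\alpha}.\tag{5.4}$$

Now let
$$G_N=\min\Big\{1,\ \max_{N\le n\le2N}\big(|W_n-W_N|+|\widehat W_n|_\infty\big)\Big\}.$$
Since $\min(1,z)^2\le z^q$, (5.4) gives $\mathbb E[G_N^2]\le CN^{-\alpha}$.

Partition functions are affine in each $\xi_i$. For $i=(j,x)$ we therefore have
$$|G_N-G_N^{(i)}|\le\min\big\{1,\ |\xi_i-\xi_i'|\;D\widehat W_{j-1}(x)\;\theta_{j,x}V_{N-j}\big\},$$
where $\xi_i'$ is the resampled value. The three factors are independent, and $\mathbb E[(D\widehat W_{j-1}(x))^q]\le\mathbb E[\widehat W_j(x)^q]$. By Lemma 5.1 and (5.4),
$$\mathcal D(G_N)\le C\sum_{j\ge1}j^{-1-\alpha}\big(1+(N-j)_+\big)^{-\alpha}\le CN^{-\alpha}.$$

Lemma 5.2 now shows that $\sum_k\sup_{t\le1}G_{2^k}(\omega(t))$ has finite expectation. So this sum is almost surely finite, and the truncation at $1$ is inactive for large $k$. It follows that $W_n(t)$ converges uniformly on $[0,1]$ to a bounded limit, and that $|\widehat W_n(t)|_\infty\to0$ uniformly.

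It remains to bound the limit away from zero. Choose $w>0$ with $\mathbb P(\inf_nW_n\ge2w)\ge0.9$. Then choose $\ell$ with
$$\mathbb P\Big(\sup_{t\le1}|W_\infty(t)-W_\ell(t)|\le w\Big)\ge0.9 .$$
Finally choose $s\in(0,1]$ so small that, with probability at least $0.9$, no weight entering $W_\ell$ is resampled before time $s$. The event $\{\inf_{t\le s}W_\infty(t)>0\}$ then has probability at least $0.7$.

This is a tail event. Indeed, changing the trajectories of finitely many sites multiplies each $W_n(t)$ by a factor bounded away from $0$ and $\infty$, uniformly in $n$ and $t\le s$. By Kolmogorov's zero–one law, it has probability one.

Covering $[0,1]$ by finitely many translates of $[0,s]$ gives $\inf_{t\le1}W_\infty(t)>0$. In particular $|\mu_n(t)|_\infty=|\widehat W_n(t)|_\infty/W_n(t)\to0$ uniformly. ∎

### 5.3. Proof of Theorem 2.2(2)

Fix $\varepsilon>0$ and let $B_n=\{|\log W_n-\mathbb E\log W_n|\ge\varepsilon n\}$. The concentration inequality of Liu and Watbled [LW] gives $\mathbb P(B_n)\le2e^{-c_\varepsilon n}$.

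The event $B_n$ depends on at most $n(2n+1)^d$ sites. Given the clocks, the configuration after each ring has law $\mathbb P$. Hence
$$\mathbb P\big(\exists t\le1:\ \omega(t)\in B_n\big)\le2\big(1+n(2n+1)^d\big)e^{-c_\varepsilon n}.$$
The claim follows from the Borel–Cantelli lemma and stationarity. ∎
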